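\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}
\title[Infinitely generated fundamental groups]{Quasiregularly elliptic manifolds with infinitely generated fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An oriented Riemannian $n$-manifold is called \emph{quasiregularly elliptic} if it receives a non-constant quasiregular map from $\R^n$. It is known that every finitely generated subgroup of the fundamental group of such a manifold has polynomial growth, just as under non-negative Ricci curvature. We show that the analogue of Milnor's conjecture is false: for each $n\geq 4$ there is a complete quasiregularly elliptic $n$-manifold whose fundamental group is the group of dyadic rationals. For $n \geq 6$ the fundamental group can also be an infinite torsion group. In both cases the map from $\R^n$ has bounded length distortion. The main step is to construct such a map from $\R^3$ to a manifold shaped like an infinite binary tree.
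\end{abstract}
\maketitle

\section{Introduction}
The problem of deciding which manifolds receive a non-constant quasiregular map from Euclidean space goes back to Gromov and Rickman; see \cite{Gromov, RickmanBook} for background. A connected oriented Riemannian $n$-manifold $N$ which receives such a map from $\R^n$ is called \emph{quasiregularly elliptic}. If the map can be chosen to have bounded length distortion, then $N$ is called \emph{BLD-elliptic}. These classes of maps are defined in Section~\ref{Sdefs}.

The basic obstruction comes from the fundamental group. Varopoulos \cite{VSC} proved that if $N$ is closed and quasiregularly elliptic, then $\pi_1(N)$ has polynomial growth of order at most $n$. Le Donne and Pankka \cite{LP} showed that if $N$ is closed and BLD-elliptic, then $\pi_1(N)$ is virtually abelian. Open manifolds are studied in, for example, \cite{HoR, MP, PR, PRW}. In particular, Holopainen and Rickman \cite{HoR} proved that a quasiregularly elliptic manifold has finitely many ends, and Pankka and Rajala \cite{PR} extended the theorem of Varopoulos to open manifolds. Their result bounds the growth of each \emph{finitely generated subgroup} of $\pi_1(N)$. As far as we know, it has remained open whether $\pi_1(N)$ must itself be finitely generated.

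The same growth bound was proved by Milnor \cite{Milnor} for complete manifolds of non-negative Ricci curvature, and in that setting finite generation became known as Milnor's conjecture. It holds in dimension three \cite{Liu}. Bru\`e, Naber and Semola \cite{BNS7, BNS6} disproved it in dimensions at least six, and a recent preprint of Wu and Yan \cite{WY} gives counterexamples in all dimensions at least four.

In this paper we show that finite generation also fails for quasiregularly elliptic manifolds. We write $\Z[1/2]$ for the additive group of dyadic rationals.
\begin{theorem}
\label{Tmain}
For each $n\geq 4$, there exists a complete BLD-elliptic $n$-manifold $N$ such that $\pi_1(N)\cong\Z[1/2]$. In particular, $N$ is quasiregularly elliptic and $\pi_1(N)$ is not finitely generated.
\end{theorem}
\begin{remark}\normalfont
There is no such example for $n=2$, since by uniformization a quasiregularly elliptic surface is a sphere, a plane, a cylinder or a torus. Our method does not decide the remaining case $n=3$. It uses the fact that $\pi_1(SO(3))$ is finite, and the corresponding statement for $SO(2)$ is false.
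\end{remark}

The manifolds in Theorem~\ref{Tmain} are aspherical, and their fundamental groups are torsion-free. Our second result gives examples of the opposite kind.
\begin{theorem}
\label{Ttorsion}
For each $n\geq 6$, there exists a complete BLD-elliptic $n$-manifold $N$ such that $\pi_1(N)$ is the infinite torsion group $\Z[1/2]/\Z$.
\end{theorem}

Both theorems rest on a result in dimension three, and we need some definitions to state it. Throughout the paper we set
\[
\lambda=4\cdot 10^4,\qquad \mu=10^6,\qquad \rho=\lambda/\mu=1/25 .
\]
Suppose that $k\geq2$. Let $[0,\ell]$ be the union of $2k-1$ consecutive intervals, of lengths $\lambda,\lambda^2,\ldots,\lambda^k,\ldots,\lambda^2,\lambda$. Choose a smooth function $r$ on $[0,\ell]$ which equals $1$ near the endpoints, equals $\rho^k$ on the middle interval, and satisfies
\begin{equation}
\label{radius}
\rho^{i+1}\leq r\leq\rho^{i-1}\quad\text{on each interval of length }\lambda^i.
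\end{equation}
The \emph{tube} $C(k)$ is $S^2\times[0,\ell]$ with the metric $r(s)^2g_{S^2}+ds^2$, where $g_{S^2}$ is the round metric.

Let $\iota\in SO(3)$ be the half-turn about the third coordinate axis. Let $\Pi$ be the closed unit ball of $\R^3$ with the two open balls of radius $1/10$ about $(\pm1/6,0,0)$ removed. We identify one inner boundary sphere with $S^2$ by a translation and a dilation, and we transfer this identification to the other by $\iota$. Fix smooth metrics on the closed unit ball and on $\Pi$ which have the form $g_{S^2}+ds^2$ near each boundary sphere, the metric on $\Pi$ being $\iota$-invariant.

Now suppose that $2\leq k_0<k_1<\cdots$ are integers. Let $\Sigma_0$ be the unit ball with $C(k_0)$ attached along $S^2\times\{0\}$. For $j\geq1$, form $\Sigma_j$ by attaching a copy of $\Sigma_{j-1}$ to each inner sphere of $\Pi$, and $C(k_j)$ to the outer sphere. We identify $\Sigma_{j-1}$ with the first of these two copies, and set $\Sigma=\bigcup_j\Sigma_j$. Each $\Sigma_j$ is a closed $3$-ball, and so $\Sigma$ is a complete contractible Riemannian $3$-manifold. We call it the \emph{tree manifold} of the sequence $(k_j)$.
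\begin{theorem}
\label{Ttree}
Every tree manifold is BLD-elliptic.
\end{theorem}
\begin{remark}\normalfont
Three long tubes meet at each copy of $\Pi$. Their preimages must be interlaced like the Lakes of Wada, as in the constructions by Rickman \cite{Rickman85} and Drasin and Pankka \cite{DP} of quasiregular maps which omit several points. We take this picture from those papers, but we do not use their results. We need infinitely many junctions at once, with uniform bounds, and we obtain these from an extension theorem for branched covers which may be useful elsewhere (Theorem~\ref{Text}).
\end{remark}

Informally, Theorem~\ref{Tmain} follows because $\Z[1/2]$ acts on $\Sigma\times\R$. The element $2^{-j}$ translates $\R$ and exchanges the two copies of $\Sigma_{j-1}$ in $\Sigma_j$ by a half-turn. This half-turn is undone in the middle of the next tube, which is so thin that the distortion stays bounded. The idea of untwisting a group action across a small sphere, in order to make room for the next generator, is taken from \cite{BNS7}.

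Section~\ref{Sdefs} contains definitions and known results. We prove the extension theorem in Section~\ref{Sext}, and use it to prove Theorem~\ref{Ttree} in Section~\ref{Stree}. Theorem~\ref{Tmain} and Theorem~\ref{Ttorsion} are deduced in Section~\ref{Sgroups}.

\section{Bounded length distortion, branched covers and finite type}
\label{Sdefs}
A continuous map $f$ between oriented Riemannian $n$-manifolds is \emph{quasiregular} if it lies in $W^{1,n}_{loc}$ and there is a constant $K$ such that $|Df|^n\leq KJ_f$ almost everywhere. It is \emph{$L$-BLD} if it is locally Lipschitz and, for almost every $x$,
\[
J_f(x)>0\quad\text{and}\quad |v|/L\leq|Df(x)v|\leq L|v|\quad\text{for all tangent vectors } v.
\]
See \cite{MV} for the equivalent description by lengths of paths. A BLD map is non-constant and quasiregular, and products and compositions of BLD maps are BLD. A locally uniform limit of $L$-BLD maps is $L^{2n-1}$-BLD. Indeed, it is locally $L$-Lipschitz, and its Jacobian is at least $L^{-n}$ by the weak continuity of Jacobians.

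We use standard piecewise linear (PL) topology, for which we refer to \cite{RS}. By a \emph{branched cover} we mean a PL map $f:X\to M$ between oriented PL manifolds of the same dimension such that $f^{-1}(\partial M)=\partial X$, and such that $f$ is injective and orientation-preserving on each top-dimensional simplex of some triangulation.

A \emph{punctured sphere} is the complement in $S^3$ of the interiors of finitely many disjoint PL balls. We need the following special case of a theorem of Berstein and Edmonds \cite{BE}, which was extended to more than two boundary components in \cite{HR} and \cite{PRW}.
\begin{lemma}
\label{LBE}
Suppose that $M$ is a punctured sphere with boundary components $Z_1,\ldots,Z_q$, where $q\geq2$. Suppose that $\beta_i:Z_i\to Z_i$ are branched covers, all of the same degree $d\geq3$. Then there is a branched cover $M\to M$ which extends each $\beta_i$.
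\end{lemma}

To obtain uniform bounds we treat many polyhedra at once. Let $\mathcal R$ be a countable disjoint union of copies of $\R^3$. A \emph{unit cube} is a set $z+[0,1]^3$, with $z\in\Z^3$, in one of the copies. A \emph{translation} is a translation by an integer vector, possibly combined with a change of copy. A closed polyhedron $X\subset\mathcal R$ has \emph{finite type} if, up to translation, there are only finitely many pairs $(Q,X\cap Q)$ with $Q$ a unit cube. A PL map from $X$ to a compact polyhedron has \emph{finite type} if, in addition, it has only finitely many restrictions to these sets, up to translation. The word \emph{bounded} always means bounded uniformly over $\mathcal R$.

Given finitely many objects of finite type, there is a $\Z^3$-periodic triangulation, refining the unit cubes, in which the polyhedra are subcomplexes and the maps are affine on simplices. Only finitely many configurations occur in sets of bounded diameter. When we make choices in such sets, we always make the same choice for configurations which differ by a translation, so that finite type is preserved. The derivative of a branched cover of finite type takes only finitely many values, and so such a map is BLD.
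\begin{lemma}
\label{Lcollar}
Suppose that $X\subset\mathcal R$ is a $3$-manifold of finite type. Then there is a PL collar $c:\partial X\times[0,1]\to X$, with fibres of bounded diameter and image of finite type, such that $(\phi\times\id)\circ c^{-1}$ has finite type whenever $\phi$ is a map of finite type defined on $\partial X$.
\end{lemma}
\begin{proof}
Take a periodic triangulation in which $\partial X$ is a full subcomplex of $X$. The dual cells $D(\sigma,X)$, where $\sigma$ is a simplex of $\partial X$, form a regular neighbourhood of $\partial X$. We define homeomorphisms $D(\sigma,\partial X)\times[0,1]\to D(\sigma,X)$ by downward induction on $\dim\sigma$. At each step the map is already prescribed on a ball in the boundary, and so it extends. The choice can be made to depend only on the star of $\sigma$, and the lemma follows.
\end{proof}

Finally, let $B$ be a regular tetrahedron inscribed in $S^2$. The surface $\partial B$, with its path metric, is the quotient of the plane by the group generated by the half-turns about the vertices of a triangular lattice. Multiplication by a positive integer $m$ therefore induces a branched cover
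\[
P_m:\partial B\to\partial B .
\]
This is a Latt\`es map; compare \cite{Mayer}. It has degree $m^2$, it multiplies the length of every path by $m$, and $P_m\circ P_{m'}=P_{mm'}$.

\section{An extension theorem for branched covers}
\label{Sext}
In this section we prove a version of Lemma~\ref{LBE} for domains of unbounded size. The price of the uniform bounds is that the boundary maps must be composed with fixed maps of high degree.
\begin{theorem}
\label{Text}
Suppose that $M$ is a punctured sphere with boundary components $Z_1,\ldots,Z_q$, where $q\geq1$. Suppose that $X\subset\mathcal R$ is a $3$-manifold of finite type, that $\partial X$ is the disjoint union of surfaces $\partial_1X,\ldots,\partial_qX$, and that $\phi_i:\partial_iX\to Z_i$ are branched covers of finite type. Suppose also that:
\begin{enumerate}[(a)]
\item every point of $X$ is joined to $\partial X$ by a path in $X$ of bounded diameter;\label{Ha}
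\item for some regular values $a_i\in Z_i$, the set $\bigcup_i\phi_i^{-1}(a_i)$ can be partitioned into $q$-tuples, each of which has one point on each $\partial_iX$ and lies in a connected subset of $X$ of bounded diameter.\label{Hb}
\end{enumerate}
Then there is a positive integer $d_0$ with the following property. If $\beta_i:Z_i\to Z_i$ are branched covers whose degrees are equal and divisible by $d_0$, then the maps $\beta_i\circ\phi_i$ extend to a branched cover $X\to M$ of finite type.
\end{theorem}
Here a \emph{regular value} is a point outside the images of the edges of the triangulation. Most of the work is in the case that the target is a ball.
\begin{lemma}
\label{Lball}
Suppose that $Y\subset\mathcal R$ is a $3$-manifold of finite type, and that every point of $Y$ is joined to $\partial Y$ by a path in $Y$ of bounded diameter. Suppose that $\phi:\partial Y\to\partial B$ is a branched cover of finite type. Then there is a branched cover $\beta:\partial B\to\partial B$ such that $\beta\circ\phi$ extends to a branched cover $Y\to B$ of finite type.
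\end{lemma}
\begin{proof}
We first extend $\phi$ without regard to orientation. We then correct the orientation by a device which goes back to Alexander \cite{Alexander}, at the cost of making holes in $Y$. Finally we remove the holes by joining them to $\partial Y$ with tunnels.

Regard $B\setminus\inte\frac12B$ as a PL collar of $\partial B$, and map a collar of $\partial Y$ to it by $\phi\times\id$, using Lemma~\ref{Lcollar}. Let $Y_1$ be the closure of the rest of $Y$. Take a periodic triangulation in which $\partial Y_1$ is a full subcomplex of $Y_1$ and our map is affine on the simplices of $\partial Y_1$. Send each interior vertex of $Y_1$ to a point of $\inte\frac12B$ which depends only on the class of the vertex modulo $2\Z^3$, and extend affinely. If these finitely many points are in general position, then the resulting map $h:Y\to B$ is injective on each tetrahedron.

Suppose that $h$ reverses the orientation of a tetrahedron $\sigma\subset Y_1$. Remove the interior of a smaller concentric tetrahedron, which we call the \emph{hole} in $\sigma$. Map the remaining shell onto $B\setminus\inte h(\sigma)$ by a PL homeomorphism which agrees with $h$ on $\partial\sigma$. This homeomorphism preserves orientation. Doing this for all such $\sigma$ gives a branched cover $h_0:Y_0\to B$ of finite type, where $Y_0$ is $Y$ with the holes removed. The boundary of each hole is mapped homeomorphically onto $\partial B$.

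Since $h_0$ has finite type, there is a triangulation of $B$ whose pullback makes $h_0$ simplicial. If $\mathcal L$ is its $1$-skeleton, then $h_0$ is a covering map over $B\setminus\mathcal L$. By hypothesis, the boundary of each hole is joined to $\partial Y$ by a chain of boundedly many tetrahedra of $Y_0$, in which consecutive members share a face. These chains have only finitely many images in $B$. Hence there are finitely many proper arcs $\alpha_m$ in $B\setminus\mathcal L$ with the following property: for each hole there is an $m$ such that the lift of $\alpha_m$ which starts on the boundary of the hole ends on $\partial Y$.

This property is unaffected by a homotopy of $\alpha_m$ in $B\setminus\mathcal L$ with fixed endpoints. Any arc can be unknotted by crossing changes, and by general position these can be carried out away from $\mathcal L$. So we can assume that each $\alpha_m$ is unknotted in $B$ and, after a small perturbation, that these arcs are disjoint. Choose disjoint regular neighbourhoods $U_m\subset B\setminus\mathcal L$ of the arcs. Choose also a thin collar $A$ of $\partial B$, disjoint from $\frac12B$, which meets each $U_m$ in two balls, one at each end. Let $E_m$ be the ball at the terminal end, and let $D_m$ be the disc $E_m\cap\partial B$.

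Next we define a model tunnel for each $m$. Since $\alpha_m$ is unknotted, we can identify $(B,U_m)$ with $(D\times[0,1],D'\times[0,1])$, where $D$ and $D'\subset\inte D$ are discs. Let $D''\subset\inte D'$ be a third disc. The double cover of $D$ branched over two interior points of $D'$ is an annulus, and contains two copies of $D\setminus\inte D'$. It follows that there is a branched cover $J:D\setminus\inte D''\to D$ which is the identity on $D\setminus\inte D'$. Then $J_m=J\times\id$ is a branched cover from $B$ minus the \emph{tunnel} $(\inte D'')\times[0,1]$ to $B$, and it is the identity outside $U_m$.

Consider the hole in $\sigma$, and choose $m$ as above. Let $U_\sigma$ be the corresponding lift of $U_m$, and let $A_\sigma$ be the lift of $A$ which surrounds the hole. The union of the hole, $A_\sigma$ and $U_\sigma$ is a ball $O_\sigma$ of bounded diameter. It meets $\partial Y$ in a disc $D_\sigma$, which $\phi$ maps homeomorphically onto $D_m$. The balls $O_\sigma$ are pairwise disjoint. For, distinct sets $U_\sigma$ are lifts of disjoint sets or distinct lifts of the same set, and $U_\sigma$ meets $h_0^{-1}(A)$ only in $A_\sigma$ and in a component which touches $\partial Y$.

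Remove the lift of the tunnel from $U_\sigma$, and replace $h_0$ by $J_m\circ h_0$ on the rest of $U_\sigma$. The hole and the tunnel together form a ball which meets $\partial O_\sigma$ in a disc inside $D_\sigma$. So the part of $O_\sigma$ which remains is again a ball, and there is a PL homeomorphism from $O_\sigma$ onto it which is the identity on $\partial O_\sigma\setminus\inte D_\sigma$. Precomposing with these homeomorphisms, we obtain a branched cover $h_1:Y\to B$ of finite type, which equals $h_0$ outside the balls $O_\sigma$. The map $h_0$ identifies $A_\sigma\cup U_\sigma$ with a model which depends only on $m$. We can therefore choose the homeomorphisms so that
\[
h_1=\beta_m\circ\phi\quad\text{on }D_\sigma,
\]
where $\beta_m:D_m\to\partial B$ depends only on $m$ and is the identity on $\partial D_m$. Define $\beta$ to be $\beta_m$ on each $D_m$, and the identity elsewhere.

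It remains to correct $h_1$ on those components of $\phi^{-1}(D_m)$ which are not of the form $D_\sigma$. Extend $\beta_m$ by the identity to $\partial B$, and then to $B$ by coning. Conjugate the result by a PL homeomorphism which fixes $\partial B$ pointwise and takes the cone over $D_m$ to $E_m$. This gives a branched cover $b_m:B\to B$ which equals $\beta_m$ on $D_m$ and is the identity outside $E_m$. Each of the remaining components lies in a lift of $E_m$, and these lifts are disjoint from one another and from the balls $O_\sigma$. We replace $h_1$ by $b_m\circ h_1$ on each of them. The resulting map has finite type and equals $\beta\circ\phi$ on $\partial Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Text}]
Map a collar of $\partial X$ to a collar of $\partial M$ by the maps $\phi_i\times\id$. Let $X'$ and $M'$ be the closures of the complements of these collars. We use the collars to transfer the points $a_i$ and the tuples in (\ref{Hb}) to $\partial M'$ and $\partial X'$.

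Suppose that $q\geq2$. By a \emph{star} we mean a tree with $q$ legs, which meets the boundary only in the ends of its legs. Join the points $a_i$ by a star in $M'$. By (\ref{Hb}), each tuple is the set of ends of a star in $X'$ of bounded diameter, and we can take all these stars to be translates of finitely many models. By general position we can assume that, away from their ends, the models project to disjoint embedded sets in $\R^3/\Z^3$. Since distinct tuples are disjoint, the stars in $X'$ are then disjoint, and their union has finite type.

Thicken the star in $M'$ to a ball which meets $\partial M'$ in small discs about the points $a_i$. Thicken the stars in $X'$ to disjoint balls which meet $\partial X'$ in the lifts of these discs. Our map extends to a PL homeomorphism from each of the latter balls onto the former. Let $X_1$ and $M_1$ be the unions of the collars with the thickened stars. If $q=1$, then let $X_1$ and $M_1$ be just the collars. In either case we have a branched cover $f_1:X_1\to M_1$ of finite type.

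The closure of $M\setminus M_1$ is a ball, which we identify with $B$, and $M_1$ is a punctured sphere with $q+1$ boundary components. Let $Y$ be the closure of $X\setminus X_1$. A path from $Y$ to $\partial X$ must meet $\partial Y$, and so by (\ref{Ha}) we can apply Lemma~\ref{Lball} to $f_1|_{\partial Y}$. This gives a map $\beta$, and we set $d_0=3\deg\beta$.

Now let the $\beta_i$ have degree $d$, a multiple of $d_0$. Compose the extension to $Y$ with the cone on a branched cover of $\partial B$ of degree $d/\deg\beta$. We obtain a branched cover $Y\to B$ with boundary values $\beta_0\circ f_1$, where $\beta_0$ has degree $d$. By Lemma~\ref{LBE} there is a branched cover $g:M_1\to M_1$ which extends $\beta_0,\beta_1,\ldots,\beta_q$. The map $g\circ f_1$ on $X_1$ completes the required extension.
\end{proof}

\section{Proof of Theorem~\ref{Ttree}}
\label{Stree}
The idea is to divide a large part of $\R^3$ into regions, one for each piece of $\Sigma_j$, working from large scales to small ones. After rescaling, all the regions have finite type. A count of cubes provides hypothesis (\ref{Hb}) of Theorem~\ref{Text}, and the maps $P_m$ allow us to pass from one scale to the next. We set
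\[
\delta=10^{-4}\quad\text{and}\quad\nu=\mu^2=(\lambda/4)^3,
\]
and we note that $\lambda\delta=4$.

We consider finite rooted trees in which each vertex has one \emph{upward} edge, numbered $1$, and either no \emph{downward} edges or two, numbered $2$ and $3$. The upward edge of the root has only one endpoint. A \emph{pattern} is a labelling of the unit cubes of $\R^3$ by the vertices and edges of such a tree, with two properties. Firstly, only finitely many cubes are labelled by vertices. Secondly, if two cubes intersect, then either their labels are equal, or one is a vertex and the other is an edge at that vertex. A cube with label $v$ is called a \emph{$v$-cube}.

For a unit cube $Q=z+[0,1]^3$ and $i\in\{1,2,3\}$, let $p_i(Q)=z+3i\delta(1,1,1)$. Suppose that $e$ is the edge numbered $i$ at $v$. Let $\Gamma_{v,e}$ be the graph consisting of the points $p_i(Q)$, where $Q$ is a $v$-cube, together with the segments $[p_i(Q),p_i(Q')]$, where $Q'$ shares a face with $Q$ and has label $v$ or $e$. Let $T_e$ be the closed $\delta$-neighbourhood, in the maximum norm, of the union of the $e$-cubes and the graphs $\Gamma_{v,e}$. Let $W_v$ be the closure of the part of the union of the $v$-cubes which lies in none of the sets $T_e$.

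A point of the thickened graph $\Gamma_{v,e}$ has at least two coordinates in $[(3i-1)\delta,(3i+1)\delta]$ modulo $1$. It is also at distance at least $2\delta$ from every cube whose label is neither $v$ nor $e$. It follows that the sets $T_e$ are pairwise disjoint. The $\delta$-neighbourhood of a union of unit cubes is a manifold, and the thickened graphs cross its boundary only in flat squares. Hence each $T_e$, and so each $W_v$, is a $3$-manifold made of cubes of side $\delta$. The boundary of $W_v$ is the disjoint union of the surfaces
\[
S_{v,e}=W_v\cap T_e,
\]
where $e$ is an edge at $v$. No face of these surfaces lies in a face of a unit cube.

If $Q$ is a $v$-cube, then $W_v\cap Q$ is obtained from $Q$ by removing thin neighbourhoods of some of its faces, edges and corners, and of at most three well-separated graphs. So it has connected interior. Moreover, each $S_{v,e}$ meets the interior of $Q$.

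Next we define boundary maps. Orient $S_{v,e}$ as the boundary of $W_v$ if $e$ is the upward edge at $v$, and in the opposite way otherwise. Cut each square of $S_{v,e}$ into two triangles. Dividing a triangle into three, from an interior point, raises the number of triangles by two. So we can arrange that $S_{v,e}$ has exactly $b$ triangles in every $v$-cube, where $b$ is an even absolute constant. Regard $\partial B$ as two triangles glued along their boundaries, with vertices $0,1,2$. Send the barycentre of each $i$-simplex of $S_{v,e}$ to the vertex $i$, and send each triangle of the barycentric subdivision to whichever half of $\partial B$ makes the map preserve orientation. This defines a branched cover $\phi_{v,e}:S_{v,e}\to\partial B$, and
\begin{equation}
\label{count}
\text{each regular value of }\phi_{v,e}\text{ has exactly }3b\text{ preimages in each $v$-cube.}
\end{equation}

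We now describe how to \emph{refine} a pattern. There are two kinds of refinement. In a \emph{plain} refinement the tree is unchanged. In a \emph{branching} refinement each leaf $v$ is given two downward edges $e_1,e_2$, which lead to new leaves $v_1,v_2$. In both cases we label the \emph{small cubes}, by which we mean those of the grid of side $1/\lambda$. Since $\lambda\delta$ is an integer, each small cube lies in exactly one of the sets $T_e$ and $W_v$. Those in $T_e$ are labelled $e$.

Suppose that $Q$ is a $v$-cube, and translate so that $Q=[0,1]^3$. The boxes
\[
R_1=[11\delta,\tfrac12-\delta]\times[11\delta,1-11\delta]^2,\qquad
R_2=[\tfrac12+\delta,1-11\delta]\times[11\delta,1-11\delta]^2
\]
lie in the interior of $W_v$. Give the label $v$ to all the small cubes in $W_v\cap Q$ outside these boxes. Their total volume is at most $68\delta<1/64$, and so there are fewer than $\nu$ of them. Give the label $v$ also to small cubes of $R_1$, layer by layer from the bottom, until exactly $\nu$ small cubes in $Q$ have this label. The cubes added in this way lie below height $1/10$.

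If $v$ does not branch in this refinement, then label the remaining small cubes of $R_1\cup R_2$ by the upward edge at $v$. If $v$ does branch, then give the labels $v_1$ and $v_2$ to the small cubes in
\[
\Lambda_1=[\tfrac18,\tfrac38]\times[\tfrac12,\tfrac34]^2\quad\text{and}\quad
\Lambda_2=[\tfrac58,\tfrac78]\times[\tfrac12,\tfrac34]^2
\]
respectively, and give the label $e_i$ to the remaining small cubes of $R_i$. Note that each $\Lambda_i$ consists of exactly $\nu$ small cubes.

After dilation by $\lambda$, this labelling is again a pattern. We denote the associated sets and maps, scaled back by $1/\lambda$, by $T'_e$, $W'_v$, $\Gamma'_{v,e}$, $S'_{v,e}$ and $\phi'_{v,e}$. For an old vertex $v$, and an edge $e$ at $v$ in the new tree, set
\[
V_{v,e}=W_v\cap T'_e .
\]
Each old set $T_e$ lies in the interior of $T'_e$. Hence $V_{v,e}$ is a $3$-manifold, and
\[
\partial V_{v,e}=
\begin{cases}
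S_{v,e}\cup S'_{v,e},&\text{if $e$ is an old edge,}\\
S'_{v_i,e}\cup S'_{v,e},&\text{if $e=e_i$ is a new edge.}
\end{cases}
\]
The manifold $W_v$ is cut by the new surfaces into $W'_v$, the sets $V_{v,e}$ and, if $v$ branches, $W'_{v_1}$ and $W'_{v_2}$.
\begin{lemma}
\label{Lconn}
Suppose that $Q$ is a $v$-cube of the old pattern. Then $V_{v,e}\cap Q$ is connected.
\end{lemma}
\begin{proof}
Any two small $v$-cubes in $Q$ are joined by a chain of such cubes in which consecutive members share a face. So the part $H$ of $\Gamma'_{v,e}$ which they span is a connected subset of $V_{v,e}\cap Q$. We show that each $x\in V_{v,e}\cap Q$ can be joined to $H$.

If $x$ lies in a small $e$-cube in one of the boxes, then we follow a straight row of small $e$-cubes, in a direction which misses $\Lambda_1\cup\Lambda_2$, until we reach a small $v$-cube. A segment of $\Gamma'_{v,e}$ then leads to $H$. If $x\in S_{v,e}$, then $x$ lies in a face shared by a small $e$-cube and a small $v$-cube, both in $Q$, and we move in this face to the segment of $\Gamma'_{v,e}$ which crosses it.

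Otherwise $x$ lies in a small cube in $Q$ labelled by a vertex. If $x$ is in a thickened graph, then we move along that graph, either to $H$ or from $\Lambda_i$ to a small $e$-cube. If not, then $x$ is within $\delta/\lambda$ of a small $e$-cube. This cube can be taken in $Q$, because no face of $\partial T_e$ lies in a face of a unit cube. Moving straight towards it, we arrive at one of the first two cases.
\end{proof}

Let $\Pi_0$ be the polyhedral version of $\Pi$, in which each of the three balls is replaced by the corresponding copy of $B$. Each component of $\partial\Pi_0$ is identified with $\partial B$. Fix bi-Lipschitz homeomorphisms from $B$ to the unit ball, and from $\Pi_0$ to $\Pi$, which are given on each boundary component by the radial projection $\partial B\to S^2$.
\begin{lemma}
\label{Lmodels}
There are a positive integer $d$ and a constant $L_0$ such that, for every pattern and each of its refinements, the following hold.
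\begin{enumerate}[(a)]
\item For each vertex $v$ there is an $L_0$-BLD branched cover $f_v$ from $W_v$ to $B$ (if $v$ is a leaf) or to $\Pi_0$ (otherwise), which equals $P_d\circ\phi_{v,e}$ on each $S_{v,e}$.
\item For each $V_{v,e}$ there is an $L_0$-BLD branched cover $f_{v,e}:V_{v,e}\to\partial B\times[0,1]$, which equals $P_{d\mu}\circ\phi_{v,e}$ on an old boundary surface $S_{v,e}$, and equals $P_d\circ\phi'_{w,e}$ on a new boundary surface $S'_{w,e}$.
\end{enumerate}
In (a) the upward edge corresponds to the outer boundary. In (b) the surface which is higher in the tree is mapped to $\partial B\times\{1\}$.
\end{lemma}
\begin{proof}
There are countably many patterns. Place each of the regions in its own copy of $\R^3$, and form three disjoint unions, according to the target. These manifolds and their boundary maps have finite type. We apply Theorem~\ref{Text} to each of them. In (a) we use the boundary maps $\phi_{v,e}$. In (b) we use $P_\mu\circ\phi_{v,e}$ on the old surfaces and $\phi'_{w,e}$ on the new ones. Our orientation convention ensures that all these maps preserve the boundary orientation.

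Each region lies in the union of the $v$-cubes, and meets each $v$-cube $Q$ in a connected set which contains boundary points. This gives hypothesis (\ref{Ha}). For hypothesis (\ref{Hb}) it is then enough to show that each boundary map of the region takes a regular value the same number of times in $Q$. In (a) this number is $3b$, by (\ref{count}). In (b) it is $3b\mu^2$ for an old surface, since $P_\mu$ has degree $\mu^2$. It is $3b\nu$ for a new surface $S'_{w,e}$, since $Q$ contains exactly $\nu$ small $w$-cubes. These numbers are equal.

Let $d$ be a common multiple of the three integers $d_0$, and take every $\beta_i$ to be $P_d$. The extensions have finite type, and so they are BLD with a common constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Ttree}]
Fix $j\geq1$ and set $\kappa=k_j-1$. Let $\mathcal P_\kappa$ be the pattern whose tree has one vertex, in which one cube is labelled by this vertex and all the others by its upward edge. For $k=\kappa,\kappa-1,\ldots,1$, let $\mathcal P_{k-1}$ be the refinement of $\mathcal P_k$ which is branching if $k\in\{k_0,\ldots,k_{j-1}\}$, and plain otherwise. We call this \emph{step $k$}. We dilate $\mathcal P_k$ so that its cubes have side $\lambda^k$.

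Let $W$ be the region of the single vertex of $\mathcal P_\kappa$. Then $W$ is cut into the regions $W_v$ of $\mathcal P_0$ and the regions $V_{v,e}$ from all the steps. An edge created at step $k_i$ receives one region at that step, and two at each later step, one at each end. From bottom to top these regions belong to the steps $1,2,\ldots,k_i,\ldots,2,1$, and so they correspond to the intervals in the definition of $C(k_i)$. The upward edge of the root receives regions corresponding to the first $\kappa$ intervals of $C(k_j)$. Thus the regions correspond exactly to the pieces of $\Sigma_j$ below the middle interval of its last tube.

We define $f_j:W\to\Sigma$ as follows. On a region $W_v$ of $\mathcal P_0$ we use $f_v$, followed by our fixed homeomorphism onto the corresponding ball or copy of $\Pi$. On a region $V_{v,e}$ of step $k$ we use
\[
x\mapsto(P_{\mu^{k-1}}\times\id)\bigl(f_{v,e}(\lambda^{-k}x)\bigr).
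\]
This is followed by radial projection in the first factor, and by the increasing affine map of $[0,1]$ onto the corresponding interval of length $\lambda^k$ in the second.

On a surface $S_{v,e}$ of $\mathcal P_k$, the definitions from the two sides both give the radial projection of $P_{d\mu^k}(\phi_{v,e}(\lambda^{-k}x))$. Hence $f_j$ is continuous. On a region of step $k$, the maps which follow $f_{v,e}$ multiply vertical lengths by $\lambda^k$. They multiply horizontal lengths by a factor comparable to $\mu^{k-1}r(s)$, and by (\ref{radius}) this is comparable to $\mu^k\rho^k=\lambda^k$. These factors cancel the dilation by $\lambda^{-k}$. It follows that $f_j$ is $L$-BLD, with $L$ independent of $j$.

Choose $x_j\in W$ with $f_j(x_j)\in\Sigma_0$. The set $f_j(\partial W)$ is at distance at least $\lambda^\kappa$ from $\Sigma_0$, and so $W$ contains the ball of radius $\lambda^\kappa/L$ about $x_j$. These radii tend to infinity with $j$. Since $\Sigma$ is complete, a subsequence of the maps $x\mapsto f_j(x_j+x)$ converges locally uniformly, by the Arzel\`a--Ascoli theorem. The limit is a BLD map from $\R^3$ to $\Sigma$.
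\end{proof}

\section{Proofs of Theorem~\ref{Tmain} and Theorem~\ref{Ttorsion}}
\label{Sgroups}
Both theorems are obtained from the following construction. Suppose that $F$ is a complete, simply connected, oriented Riemannian manifold, and that $G$ is an abelian group which acts freely on $F$ by orientation-preserving isometries. Suppose that $G$ is the union of subgroups $G_0\subset G_1\subset\cdots$, each of which acts properly discontinuously and has index two in the next. For $j\geq1$, let $\chi_j:G_j\to\{I,\iota\}$ be the homomorphism with kernel $G_{j-1}$.
\begin{lemma}
\label{Laction}
Suppose that for each $j\geq1$ there is a smooth map $H_j:[0,1]\times F\to SO(3)$, with bounded derivative, such that
\begin{equation}
\label{Heq}
H_j(0,gy)=\chi_j(g)H_j(0,y)\quad\text{and}\quad H_j(1,y)=I,\quad\text{for } g\in G_j,\ y\in F.
\end{equation}
Then there exist a tree manifold $\Sigma$, a complete oriented Riemannian manifold $N$ with $\pi_1(N)\cong G$, and a BLD covering map $\Sigma\times F\to N$.
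\end{lemma}
\begin{proof}
Choose integers $2\leq k_0<k_1<\cdots$ such that
\begin{equation}
\label{thin}
2\rho^{k_j}\sup|DH_j|\leq1/2,\quad\text{for } j\geq1,
\end{equation}
where we use the operator norm on matrices. Let $\Sigma$ be the corresponding tree manifold. We define inductively a smooth, orientation-preserving action of $G_j$ on $\Sigma_j\times F$ with the following properties:
\begin{enumerate}[(i)]
\item it covers the given action on $F$;
\item near the boundary it has the form $g(x,y)=(x,gy)$;
\item the derivative of each element has all its singular values in $[1/2,2]$.
\end{enumerate}
For $j=0$ we set $g(x,y)=(x,gy)$ everywhere.

Suppose that $j\geq1$, and choose $h\in G_j\setminus G_{j-1}$. Denote the points of the two copies of $\Sigma_{j-1}\times F$ by $(x,y)_0$ and $(x,y)_1$, and let $\tau$ be the isometry $(x,y)_0\mapsto(x,hy)_1$. An element $g\in G_{j-1}$ acts on the first copy as already defined, and on the second by $\tau g\tau^{-1}$. The element $h$ acts on the first copy by $\tau$, and on the second by $h^2\tau^{-1}$; here $h^2\in G_{j-1}$. This defines an action of $G_j$ on the union of the two copies, and it satisfies (i) and (iii). By (ii), near the boundary an element $g$ acts only on the coordinate $y$, except that it exchanges the copies when $g\notin G_{j-1}$. So the action extends smoothly to $\Pi\times F$ by the isometries
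\[
g(x,y)=(\chi_j(g)x,gy).
\]

On the tube $C(k_j)=S^2\times[0,\ell]$, choose a smooth function $\theta:[0,\ell]\to[0,1]$, with $|\theta'|\leq1$, which is $0$ below the middle interval and $1$ above it. Set
\[
g(x,s,y)=\bigl(H_j(\theta(s),gy)H_j(\theta(s),y)^{-1}x,\ s,\ gy\bigr).
\]
This is an action, since it is conjugate to the action on the last coordinate alone. By (\ref{Heq}), below the middle interval it is $(\chi_j(g)x,s,gy)$, which matches the action on $\Pi\times F$. Above the middle interval it is $(x,s,gy)$, which gives (ii). In both of these parts it is isometric. On the middle interval the sphere has constant radius $\rho^{k_j}$. So there the derivative of $g$ is the sum of a linear isometry and a map of norm at most $2\rho^{k_j}\sup|DH_j|$, and (iii) follows from (\ref{thin}). This completes the induction.

The action of $G_j$ extends that of $G_{j-1}$, and so we obtain an action of $G$ on $\Sigma\times F$. It is free by (i). If $i>j$ and $g\in G_i\setminus G_{i-1}$, then $g$ moves $\Sigma_{i-1}\times F$ off itself. Hence only elements of $G_j$ can take a point of $\Sigma_j\times F$ into $\Sigma_j\times F$, and so the action is properly discontinuous, by (i). Let $N$ be the quotient. Since $\Sigma\times F$ is simply connected, $\pi_1(N)\cong G$.

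Push the product metric forward by local inverses of the covering map, and combine the results by a partition of unity on $N$. By (iii), the covering map is $2$-BLD for this metric. Since $\Sigma\times F$ is complete, so is $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Let $G=\Z[1/2]$ act on $F=\R$ by translations, and let $G_j=2^{-j}\Z$. Let $R(t)$ be the rotation through the angle $t$ about the third axis, so that $R(\pi)=\iota$. Since $\pi_1(SO(3))$ has order two, the loop $R(t)$, $0\leq t\leq4\pi$, is null-homotopic. Hence there is a smooth map $H:[0,1]\times\R\to SO(3)$, with period $4\pi$ in the second variable, such that $H(0,t)=R(t)$ and $H(1,t)=I$. The maps $H_j(s,y)=H(s,2^j\pi y)$ have bounded derivatives and satisfy (\ref{Heq}).

Let $\Sigma$ and $N$ be as in Lemma~\ref{Laction}, and let $f:\R^3\to\Sigma$ be the BLD map given by Theorem~\ref{Ttree}. The composition of $f\times\id$ with the covering map is a BLD map $\R^4\to N$. This proves the theorem for $n=4$. For $n>4$ we use $N\times\R^{n-4}$.
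\end{proof}

\begin{proof}[Proof of Theorem~\ref{Ttorsion}]
Let $F=S^3$ be the group of unit quaternions $z+w\mathbf j$, where $z$ and $w$ are complex. Let $G_j$ be the group of complex roots of unity of order dividing $2^{j+3}$, acting by left multiplication. The union $G$ of these groups is isomorphic to $\Z[1/2]/\Z$.

Fix $j\geq1$ and set $m=2^{j+1}$, so that $G_j$ has order $4m$ and $4$ divides $m$. The map
\[
u(z+w\mathbf j)=\frac{z^m+w^m\mathbf j}{|z^m+w^m\mathbf j|}
\]
has degree $m^2$, and $u(gy)=g^mu(y)$ for $g\in G_j$. Here $g^m=\pm1$ if $g\in G_{j-1}$, and $g^m=\pm\mathbf i$ otherwise. Choose a smooth map $S^3/G_j\to S^3$ of degree $-m/4$. It lifts to a $G_j$-invariant map $u':S^3\to S^3$ of degree $-m^2$. Degrees add under pointwise multiplication, and so $uu'$ is null-homotopic. Compose a smooth homotopy from $uu'$ to the constant $1$ with a covering homomorphism $S^3\to SO(3)$ which takes $\mathbf i$ to $\iota$. The result satisfies (\ref{Heq}), and has bounded derivative since $S^3$ is compact.

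Let $\Sigma$ and $N$ be as in Lemma~\ref{Laction}. There is a BLD map $\R^3\to S^3$, obtained by folding the unit cubes alternately onto the two halves of the double of a cube. Taking its product with the map from Theorem~\ref{Ttree}, and composing with the covering map, we obtain a BLD map $\R^6\to N$. For $n>6$ we use $N\times\R^{n-6}$.
\end{proof}

\end{document}
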